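\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{assumption}[lemma]{Assumption}
\newtcolorbox{graybox}{colback=black!6,colframe=black,boxrule=1pt,arc=0pt}
\newtcolorbox{algbox}{colback=white,colframe=black,boxrule=0.5pt,arc=0pt}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\price}{price}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}

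\title{A $(2+\eps)$-Approximation for $k$-Median in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an undirected graph with $n$ vertices and $m$ weighted edges. The \emph{$k$-median} problem asks for $k$ vertices that minimize the sum, over all vertices, of the distance to the nearest chosen one. Thorup gave a $(9+o(1))$-approximation in $\Ot(m)$ time. Polynomial-time algorithms have since reached ratio $2+\eps$ and, very recently, $1+2/e+\eps$. To our knowledge, however, no ratio below $5$ was known in $m^{1+o(1)}$ time.

We give a $(2+\eps)$-approximation that runs in $\Ot(m)$ time for every fixed $\eps>0$. It works for all $k$ and never opens more than $k$ centers.

The algorithm solves a matching problem in the metric closure of the graph without building that closure. We adapt the subset-query method that Azarmehr, Behnezhad, Chung, Ghafari, Lange, and Rubinfeld developed for matchings in a transitive closure. Our matching problem describes the \emph{changes} to a known solution. Its error therefore scales with the number of changes instead of with $k$, and this is what allows us to keep the budget of $k$ centers.
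\end{abstract}

\tableofcontents

\section{Introduction}

Consider a connected undirected graph $G=(V,E)$ with positive edge lengths, and let $d$ be its shortest-path metric. The cost of a set $S\subseteq V$ of \emph{centers} is $\cost(S)=\sum_{j\in V}d(j,S)$. In the \emph{$k$-median} problem we seek a set of at most $k$ centers of least cost, and we denote that cost by $\opt$.

The approximability of this problem has been studied for more than two decades (see Section~\ref{sec:related}). A ratio of $2+\eps$ was obtained in 2025 \cite{CGLSS25}, and a ratio of $1+2/e+\eps$ in September 2026 \cite{OAI26}. These algorithms take the table of all distances as their input. For a sparse graph, the table alone has quadratic size.

We are interested in algorithms that run in time $\Ot(m)$.\footnote{The notation $\Ot(\cdot)$ hides a fixed power of $\log n$.} Thorup \cite{Tho05} achieved ratio $9+o(1)$ in this time. More recently, Jiang, Jin, Lou, and Lu \cite{JJLL25} implemented single-swap local search in almost-linear time; the locality gap of that method is $5$ \cite{AGK+04}. We know of no $m^{1+o(1)}$-time algorithm with ratio below $5$. This leaves open whether the ratios obtained by linear programming are available in near-linear time. We show that $2+\eps$ is.

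\begin{graybox}
\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a randomized algorithm that, given $G$ and $k$, runs in time $2^{\poly(1/\eps)}\cdot\Ot(m)$ and w.h.p.\ returns at most $k$ centers of cost at most $(2+\eps)\opt$.
\end{theorem}
\end{graybox}

Taking $G$ to be complete gives a $(2+\eps)$-approximation in time $\Ot(n^2)$ for any $n$-point metric. Theorem~\ref{thm:main} does not reach the polynomial-time ratio $1+2/e+\eps$. It is stated for the usual graph version of the problem, in which every vertex is a client and every vertex may be a center.

\subsection{Main Technique: Packing Stars With Subset Queries}

\paragraph{Background: Matchings in a closure.}
Azarmehr, Behnezhad, Chung, Ghafari, Lange, and Rubinfeld \cite{ABC+26} estimate distance to monotonicity in a stream. This amounts to estimating a maximum matching in the transitive closure of the input. They observe that finding the neighborhood of a whole set costs no more than testing one edge of the closure. Such queries on geometrically sampled sets estimate all degrees at once, and degree estimates suffice to run peeling and multiplicative weights.

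The metric closure offers the same bargain, because Dijkstra's algorithm is as fast from many sources as from one.

\begin{definition}[Subset queries]\label{def:query}
A \emph{subset query of order $t$} specifies $O(n)$ sources. Each source $e$ is located at a vertex and has a real offset $\alpha_e$. For every vertex $i$, the answer lists the $t$ sources with the largest values of $\alpha_e-d(e,i)$, together with these values.
\end{definition}

A fractional $k$-median solution is a weighted collection of \emph{stars} in the metric closure, each consisting of a hub and the clients it serves. The role of a degree is played by the total amount that the clients are willing to bid for a hub. We estimate all these totals by geometric sampling. Unlike \cite{ABC+26}, we need the packing itself and not just its value. We obtain it by sampling hubs, letting each client join the nearest sampled hub, and keeping the stars whose bids cover their price.

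\paragraph{The budget.}
Applied to the standard relaxation, this plan yields $(1+\eps)k$ centers. That is a much weaker guarantee: if the input consists of $k$ distant clusters, we cannot give up even one center to compensate.

We therefore start from a constant-factor solution $A$ and optimize over changes to it. After each center of $A$ has been moved to a median of its own cluster, some near-optimal solution has one of two forms. Either it removes only constantly many centers of $A$, or it removes $q$ centers and adds at most $(1-\sigma)q$ new ones, where
\[
\sigma:=\eps^2/32 .
\]
The first case is handled by sampling. In the second case we can tolerate an error that is a small fraction of $q$, although $q$ may be far smaller than $k$. Our main technical result achieves this accuracy. Below, $|y|=\sum_i y_i$, and $\cost(y)$ is the usual fractional cost (Section~\ref{sec:defs}).

\begin{graybox}
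\begin{theorem}\label{thm:fractional}
We are given a set $A$ of $k$ centers with $U=\cost(A)$, and an integer $q\ge 8/\sigma$. Suppose that some set $O$ satisfies $\cost(O)\le 2U$, $|A\setminus O|=q$, and $|O\setminus A|\le(1-\sigma)q$. Then $\poly(\log n,1/\eps)$ subset queries of order $2$, and $n\cdot\poly(\log n,1/\eps)$ further time, suffice to find w.h.p.\ a vector $y\in[0,1]^V$ with
\[
\cost(y)\le\cost(O)+6\eps U,\qquad |y|\le k-\sigma q/2,\qquad \sum_i y_i(1-y_i)\le 3q .
\]
Every nonzero entry of $y$ is at least $1/T$, where $T=\poly(1/\eps)\log n$.
\end{theorem}
\end{graybox}

\paragraph{Rounding.}
We round $y$ with the iterative process of Byrka, Guo, Hu, Li, Wan, and Wang \cite{BGH+26}, which is the source of the factor $2$. The basic process and the form of its potential function are theirs. We give a variant that runs in few rounds of subset queries and whose number of centers is concentrated at the scale of $q$.

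\begin{graybox}
\begin{theorem}\label{thm:rounding}
Let $\eta\in(0,1)$ and $q\ge 10^5/\eta^5$. Let $y\in[0,1]^V$ satisfy $|y|\ge1$ and $\sum_i y_i(1-y_i)\le 3q$, and let its nonzero entries be at least $1/T$. In time $\poly(1/\eta)\cdot\Ot(Tm)$ we can sample a set $S$ such that
\[
\E[\cost(S)]\le(2+\eta)\cost(y)\qquad\text{and}\qquad \Pr\big[\,|S|>|y|+\eta q\,\big]\le\eta .
\]
\end{theorem}
\end{graybox}

For fixed $\eps$, the two theorems together take time
\[
\underbrace{\Ot(m)}_{\text{one multi-source search}}\cdot\underbrace{\poly(\log n)}_{\text{searches performed}}=\Ot(m).
\]

\subsection{Future Directions and Open Problems}

The main remaining question is whether $1+2/e+\eps$ can be reached in near-linear time. Theorem~\ref{thm:fractional} loses only $1+O(\eps)$, so the factor $2$ enters in just two places: Theorem~\ref{thm:rounding} and Lemma~\ref{lem:few}. It would also be interesting to make the dependence on $1/\eps$ polynomial, which only Lemma~\ref{lem:few} prevents, and to treat $k$-means.

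\subsection{Further Related Work}\label{sec:related}

\paragraph{Polynomial-time algorithms.}
Constant factors for $k$-median were obtained by LP rounding \cite{CGTS02}, the primal-dual method \cite{JV01}, and local search \cite{AGK+04}. Li and Svensson \cite{LS16} showed how to remove a constant number of extra centers, by an enumeration that takes $n^{O(1/\eps)}$ time. Ratio $2+\eps$ is achieved in \cite{CGLSS25,BGH+26}, and ratios below $2$ in \cite{OAI26,BCF+26}. The ratio of \cite{OAI26} is optimal when the candidate centers are prescribed, unless $\mathrm{P}=\mathrm{NP}$.

\paragraph{Fast algorithms.}
Besides \cite{Tho05,JJLL25}, fast clustering on graphs is studied in \cite{FNRS26}. Young \cite{You14} solves facility-location LPs in time nearly linear in the size of the distance table.

\paragraph{Tools.}
Estimating neighborhood sizes from random ranks goes back to Cohen \cite{Coh97}. Our price updates follow Garg and K\"onemann \cite{GK07}, and our sampling of hubs resembles parallel set cover \cite{BRS94}. The idea that two solutions either nearly agree or leave room to delete centers is due to Cohen-Addad, Klein, and Mathieu \cite{CKM19}. The first step of Lemma~\ref{lem:few} is the distance-proportional sampling familiar from parameterized clustering, as in \cite{GJK20}.

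\section{Preliminaries}

\subsection{Definitions and Notation}\label{sec:defs}

Edge lengths are positive integers bounded by $\poly(n)$. Arithmetic on reals and draws of uniform or exponential random variables take unit time. ``W.h.p.'' means with probability $1-n^{-c}$ for any desired constant $c$. We assume that $k<n$ and that $\eps$ is below a sufficiently small constant. We also assume $\eps\ge1/n$, since otherwise exhaustive search meets the time bound.

For a set $A$ of centers, a shortest-path forest rooted at $A$ partitions $V$ into \emph{cells} $V_a$, $a\in A$. We write $n_a=|V_a|$ and $c_a=\sum_{j\in V_a}d(j,a)$. By the triangle inequality, every nonempty set $O$ satisfies
\begin{equation}\label{eq:move}
n_a\,d(a,O)\le c_a+\sum_{j\in V_a}d(j,O).
\end{equation}
For $y\in[0,1]^V$ with $|y|\ge1$, we define
\[
\cost(y)=\sum_{j\in V}\min\Big\{\sum_i x_i\,d(j,i):\ 0\le x\le y,\ \sum_i x_i=1\Big\}.
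\]

\subsection{Standard Facts}

\begin{fact}[\cite{Tho05}]\label{fact:thorup}
In $\Ot(m)$ time one can find, w.h.p., a set of $k$ centers of cost $O(\opt)$.
\end{fact}

\begin{fact}\label{fact:query}
A subset query of order $t\le\poly(n)$ can be answered in $O(tm\log n)$ time.
\end{fact}
\begin{proof}
Run Dijkstra's algorithm on (vertex, source) pairs, breaking ties by source, and let each vertex accept its first $t$ distinct sources. A source that is among the best $t$ at a vertex is also among the best $t$ along its shortest path to that vertex.
\end{proof}

\begin{fact}[cf.\ \cite{Ind99}]\label{fact:median}
In a connected graph with at most $n$ vertices, $O(\eps^{-2}\log n)$ runs of Dijkstra's algorithm find a $(1+\eps)$-approximate $1$-median w.h.p.
\end{fact}
\begin{proof}
Return the vertex with the least total distance to a uniform sample of that size. Let $F(v)$ be the average distance to $v$, let $v^*$ minimize $F$, and suppose $F(v)>(1+\eps)F(v^*)$. Put $D=d(v,v^*)\le F(v)+F(v^*)$. For a uniform $j$, the difference $d(j,v)-d(j,v^*)$ lies in $[-D,D]$ and has mean at least $\eps D/3$. By Hoeffding's inequality, $v^*$ beats $v$ w.h.p.
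\end{proof}

\section{Global Star Packing}\label{sec:global}

Fix $A$, $U$, $q$, and $O$ as in Theorem~\ref{thm:fractional}. In this section we formulate a packing problem and solve it with the help of an oracle. Section~\ref{sec:impl} implements the oracle.

\subsection{The Packing Problem}

A center $a\in A$ is \emph{heavy} if $c_a>\eps U/q$, and \emph{light} otherwise. There are at most $q/\eps$ heavy centers. Let $\Lambda=12U/(\sigma q)$; this will be the reward for removing a center. We create two kinds of \emph{items}, each with a location, a weight $w_e$, and a reach $r_e$.
\begin{itemize}
\item Each $a\in A$ has a \emph{center item} $[a]$, located at $a$. Its weight is $n_a$ if $a$ is light and $\eps n_a$ if $a$ is heavy. Its reach is $r_{[a]}=\Lambda/w_{[a]}$.
\item Each $j\in V_a$ has a \emph{client item} $j$ of weight $1$, located at $j$. Its reach is $d(j,a)$ if $a$ is light and $d(j,a)+r_{[a]}$ if $a$ is heavy.
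\end{itemize}
The value of an item $e$ at a vertex $i$ is $\val(e,i)=w_e(r_e-d(e,i))$.

A \emph{star} $s$ consists of a hub $i_s\in V$ and a set of items that have positive value at $i_s$. We require that this set not contain $[i_s]$, and we write $e\in s$ for its members. The star \emph{uses} its members, and it also uses $[i_s]$ if $i_s\in A$. It is \emph{new} if $i_s\notin A$. Let $\val(s)=\sum_{e\in s}\val(e,i_s)$, and let $\drop(s)$ be the number of center items among its members. Informally, $[a]\in s$ means that we remove $a$ and reroute its cell to $i_s$.

A \emph{packing} is a vector $x\ge0$ on the stars such that
\[
\sum_{s\text{ uses }e}x_s\le1\quad\text{for every item }e,\qquad
\sum_{s\text{ new}}x_s\le(1-\sigma)q,\qquad
\drop(x)\le q .
\]
Here $\drop$ and $\val$ are extended linearly. Define $W=\sum_{j\in V}r_j+\Lambda q$. The bound on the number of heavy centers gives $W\le U+\Lambda q/\eps^2+\Lambda q=O(U/\eps^4)$.

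\begin{lemma}\label{lem:witness}
There is a $0/1$ packing $x^*$ with $W-\val(x^*)\le\cost(O)+5\eps U$.
\end{lemma}
\begin{proof}
Create one star for each $o\in O$. Put each of the $q$ items $[a]$ with $a\in A\setminus O$ in the star of the nearest $o$. Do the same with every client, except for those in cells of light centers of $A\setminus O$. Finally, discard the members of nonpositive value, which does not decrease the total value. The result is a packing.

In $W-\val(x^*)$, a client that was placed in a star contributes at most $d(j,O)$. A light $a\in A\setminus O$ and its clients contribute at most $c_a+n_a d(a,O)$. By \eqref{eq:move}, this exceeds $\sum_{j\in V_a}d(j,O)$ by at most $2c_a\le2\eps U/q$. The items of the heavy centers of $A\setminus O$ contribute at most $\eps\sum_a n_a d(a,O)\le\eps(U+\cost(O))\le3\eps U$.
\end{proof}

For a packing $x$, let $X_j=\sum_{s\ni j}x_s$ and $z_a=\sum_{s\ni[a]}x_s$. Define
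\[
\lp(x)=\sum_{j\in V}\Big(\sum_{s\ni j}x_s\,d(j,i_s)+(1-X_j)\,r_j\Big)+\sum_{a\in A}w_{[a]}\sum_{s\ni[a]}x_s\,d(a,i_s)\ \ge\ 0 .
\]
Expanding the definition of $\val$ shows that
\begin{equation}\label{eq:lp}
W-\val(x)=\lp(x)+\Lambda\,(q-\drop(x)).
\end{equation}

\begin{lemma}\label{lem:convert}
Let $x$ be a packing. Set $y_a=1-z_a$ for $a\in A$, and $y_i=\min\{1,\sum_{s:\,i_s=i}x_s\}$ for $i\notin A$. Then $|y|\ge1$ and $\cost(y)\le\lp(x)$.
\end{lemma}
\begin{proof}
Fix a client $j\in V_a$. It first takes mass $x_s$ from the hub of each star $s\ni j$. Among these stars, let $X'$ be the mass of those with hub $a$, and $X''$ the mass of those containing $[a]$. No star is of both kinds, so $X'+X''\le X_j$.

For the remaining $1-X_j$, the client may take up to $1-z_a-X'\ge 0$ from $a$. It may also take up to $x_s$ from the hub of each star that contains $[a]$ but not $j$. These amounts total $1-X'-X''\ge1-X_j$. No vertex $i$ supplies more than $y_i$: for $i\in A$, the stars with hub $i$ have mass at most $1-z_i$.

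Suppose $a$ is heavy. Every star containing $[a]$ has its hub within distance $r_{[a]}$ of $a$, so the remainder costs at most $(1-X_j)r_j$. Suppose $a$ is light. Then the remainder costs at most $(1-X_j)d(j,a)+\sum_{s\ni[a]}x_s\,d(a,i_s)$, and $V_a$ has $w_{[a]}$ clients. Summing over $j$ proves the lemma.
\end{proof}

\subsection{The Algorithm}

Choose $\delta=\Theta(\eps^5)$ such that $5\delta W\le\eps U$, and let $T=\lceil2\delta^{-2}\ln(2n+2)\rceil$.

\begin{assumption}[\textsc{MaximalStars}]\label{as:oracle}
The oracle receives a real $\alpha_e$ for each item and a threshold $\tau_i>0$ for each vertex. Define the \emph{bid} $b(e,i)=w_e\max\{0,\alpha_e-d(e,i)\}$, except that $b([i],i)=0$ for $i\in A$. The oracle returns a list of hubs, each with a set of items that bid positively for it, such that:
\begin{enumerate}
\item no item is used twice, where a hub $a\in A$ counts as using $[a]$;
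\item each listed hub $i$ receives bids totalling at least $\tau_i$ from its set;
\item for each vertex $i$, either $i\in A$ and $[i]$ is used, or the unused items bid at most $(1+\delta)\tau_i$ for $i$ in total.
\end{enumerate}
\end{assumption}

Scale the two global packing constraints so that every constraint has right-hand side $1$. Each constraint $c$ has a \emph{load} $\ell_c$ and a \emph{price} $\pi_c=(1+\delta)^{\ell_c}$, and we let $Z=\sum_c\pi_c$. The price of a star is the sum of its constraint coefficients, weighted by these prices. Explicitly, $\price(s)=f_{i_s}+\sum_{e\in s}\pi'_e$, where
\[
f_a=\pi_{[a]}\ \ (a\in A),\qquad f_i=\frac{\pi_{\mathrm{new}}}{(1-\sigma)q}\ \ (i\notin A),\qquad \pi'_j=\pi_j,\qquad \pi'_{[a]}=\pi_{[a]}+\frac{\pi_{\mathrm{drop}}}{q}.
\]

\begin{algbox}
\textbf{Algorithm 1:} \textsc{PackStars}$(\hat v)$

Start with $x=0$ and all loads zero. While all loads are at most $T-2$, and for at most $7T/\delta$ iterations:
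\begin{enumerate}
\item Set $\rho=(1+2\delta)Z/\hat v$. Call \textsc{MaximalStars} with $\alpha_e=r_e-\pi'_e/(\rho w_e)$ and $\tau_i=f_i/\rho$.
\item Scan the returned list. Give each star the largest weight $t_s\le1$ for which the weights of this iteration satisfy the two global constraints. Stop after the first star whose weight is below $1$.
\item Add $t_s/T$ to each $x_s$. Add to each load the left-hand side of its constraint at the vector $(t_s)$.
\end{enumerate}
Return $x$.
\end{algbox}

With these parameters, $b(e,i)=\max\{0,\val(e,i)-\pi'_e/\rho\}$ for $e\neq[i]$. Hence the oracle returns valid stars, and each of them satisfies
\begin{equation}\label{eq:paid}
\price(s)\le\rho\val(s).
\end{equation}
We call an iteration \emph{full} if every returned star gets weight $1$, and \emph{truncated} otherwise.

\subsection{Validity}

\begin{lemma}\label{lem:valid}
The output $x$ is a packing with $z_a\le1-1/T$ for all $a\in A$. There are at most $2T$ truncated iterations.
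\end{lemma}
\begin{proof}
A load grows by at most $1$ per iteration, so all final loads are at most $T-1$. The left-hand side of constraint $c$ at $x$ equals $\ell_c/T$. A truncated iteration raises one of the two global loads by exactly $1$.
\end{proof}

\subsection{Approximation Ratio}

\begin{lemma}\label{lem:mwu}
If $0<\hat v\le v^*:=\val(x^*)$, then $\val(x)\ge(1-4\delta)\hat v$.
\end{lemma}
\begin{proof}
We first show that the loop ends because some load exceeds $T-2$. Consider a full iteration, a star $s$ of $x^*$, and a member $e\in s$. Call the pair $(e,s)$ \emph{hit} if the returned list uses $e$, or if $i_s\in A$ and the list uses $[i_s]$.

By the third property of the oracle, the members of $s$ whose pairs are not hit have total value at most $(1+\delta)\price(s)/\rho$. Since $x^*$ is a packing, its stars have total price at most $Z$. So the pairs that are not hit have total value at most
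\[
\frac{(1+\delta)Z}{\rho}=\frac{1+\delta}{1+2\delta}\,\hat v\le(1-\delta/2)\,v^* .
\]
Thus each full iteration hits value at least $\delta v^*/2$. An item is used in at most $T$ full iterations, so a pair is hit at most $2T$ times. There are therefore at most $4T/\delta$ full iterations, and fewer than $7T/\delta$ iterations in all. It follows that $Z\ge(1+\delta)^{T-2}$ at the end.

Next, $(1+\delta)^u\le1+\delta u$ for $u\in[0,1]$. By \eqref{eq:paid}, one iteration increases $Z$ by at most
\[
\delta\sum_s t_s\price(s)\le\delta(1+2\delta)\,Z\sum_s t_s\val(s)/\hat v .
\]
Initially $Z\le2n+2$. Hence
\[
(T-2)\ln(1+\delta)\le\ln(2n+2)+\delta(1+2\delta)\,T\val(x)/\hat v .
\]
Dividing by $\delta T$ gives $(1+2\delta)\val(x)/\hat v\ge1-2\delta$, and the lemma follows.
\end{proof}

\section{Implementation With Subset Queries}\label{sec:impl}

We now implement Assumption~\ref{as:oracle}. As in \cite{ABC+26}, the two ingredients are an estimator based on geometric sampling and a peeling process that repeatedly halves the maximum degree.

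\subsection{Bid Estimation}

\begin{lemma}\label{lem:estimate}
Given a set $I$ of items, $O(\delta^{-3}\log^2n)$ subset queries of order $2$ suffice to estimate $\sum_{e\in I}b(e,i)$ within a factor $1\pm\delta/8$, for all $i\in V$ simultaneously, w.h.p.
\end{lemma}
\begin{proof}
For $\lambda\ge0$, let $I(i,\lambda)=\{e\in I:\ e\ne[i],\ \alpha_e-d(e,i)>\lambda\}$, and let $M(i,\lambda)$ be the total weight of this set. The quantity to be estimated is $\int_0^\infty M(i,\lambda)\,d\lambda$.

In one \emph{trial}, each $e\in I$ draws an independent exponential clock of rate $w_e\in[\eps,n]$. W.h.p.\ all clocks lie in $[n^{-C},n^{C}]$ for a suitable constant $C$. For each power $\theta$ of $1+\delta/32$ in a slightly larger range, query the items whose clocks are at most $\theta$. A query of order $2$ tells every vertex $i$ the largest value of $\alpha_e-d(e,i)$ among the queried items other than $[i]$. So for every $i$ and $\lambda$ we learn whether $I(i,\lambda)$ is empty. If it is not, we learn its least clock up to a factor $1+\delta/32$.

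This least clock is exponential with rate $M(i,\lambda)$. Over $O(\delta^{-2}\log n)$ trials, its average is w.h.p.\ within a factor $1\pm\delta/32$ of $1/M(i,\lambda)$. Each vertex $i$ has at most $2n$ distinct nonempty sets $I(i,\lambda)$, so a union bound covers all of them. The reciprocal of the observed average is thus within a factor $1\pm\delta/8$ of $M(i,\lambda)$. As a function of $\lambda$ it has at most one step per query, so we can integrate it directly.
\end{proof}

\subsection{Peeling}

The following algorithm maintains a set of \emph{free} items, initially all items, and a set of \emph{candidates}, initially $V$. The \emph{degree} of a free item is the number of candidates for which it bids positively.

\begin{algbox}
\textbf{Algorithm 2:} \textsc{MaximalStars}

For $\Delta=n,n/2,n/4,\dots$ while $\Delta\ge1$, repeat the following step $O(\delta^{-1}\log n)$ times:
\begin{enumerate}
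\item Estimate the total bid of the free items for each candidate $i$. Discard $i$ if the estimate is below $(1+\delta/2)\tau_i$.
\item Sample each remaining candidate independently with probability $p=\delta/(40\Delta)$.
\item Each free item joins the nearest sampled candidate, provided that its bid there is positive. The items $[a]$ of sampled candidates $a\in A$ do not take part.
\item Accept each sampled $i$ whose joined items bid at least $\tau_i$ in total, and append it to the list. The items it uses are no longer free. Discard every candidate $a\in A$ whose item $[a]$ is no longer free.
\end{enumerate}
\end{algbox}

\begin{lemma}\label{lem:peel}
W.h.p., Algorithm 2 satisfies Assumption~\ref{as:oracle}. It makes $\poly(\log n,1/\delta)$ subset queries of order at most $2$.
\end{lemma}
\begin{proof}
Line 3 is a single query, so the query bound follows from Lemma~\ref{lem:estimate}. The first two properties of the oracle hold by construction. We may assume that every estimate is accurate. Then a candidate discarded in line 1 has total free bid at most $(1+\delta)\tau_i$, from that time on. A candidate that survives line 1 has total free bid at least $(1+\delta/4)\tau_i$.

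We show by induction that all degrees are at most $\Delta$ when the stage for $\Delta$ begins. Consider one step of this stage, and condition on a candidate $i$ being sampled. Call a free item that bids positively for $i$ \emph{contested} if it bids positively for another sampled candidate, or if it is the item $[a]$ of a sampled $a$. This has probability at most $(\Delta+1)p\le\delta/20$. An uncontested item joins $i$. By Markov's inequality, with probability at least $3/4$ the contested items carry at most a $\delta/5$ fraction of the bids for $i$. In that case $i$ is accepted, because $(1-\delta/5)(1+\delta/4)\ge1$.

Now let $e$ be a free item whose degree after line 1 exceeds $\Delta/2$. For each candidate $i$ for which $e$ bids, consider the event that $i$ is sampled and accepted and $e$ is uncontested. It has probability at least $p/2$, and these events are disjoint. So $e$ is used in this step with probability at least $\Delta p/4=\delta/160$. Degrees never increase. Hence, w.h.p., all free items have degree at most $\Delta/2$ at the end of the stage.

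After the last stage all degrees are zero, so the remaining candidates receive no free bids. This proves the third property.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fractional}}

Run \textsc{PackStars}$(\hat v)$ for every positive multiple $\hat v\le W$ of $\delta W$, and keep the packing $x$ of largest value. Since $v^*\le W$, Lemma~\ref{lem:mwu} gives $\val(x)\ge v^*-5\delta W$. (This is trivial if $v^*<\delta W$.) By Lemma~\ref{lem:witness} and \eqref{eq:lp},
\[
\lp(x)+\Lambda(q-\drop(x))\le\cost(O)+6\eps U\le3U .
\]
Both terms on the left are nonnegative. So $\lp(x)\le\cost(O)+6\eps U$ and $\drop(x)\ge q-\sigma q/4$.

Let $y$ be the vector of Lemma~\ref{lem:convert}, and raise every nonzero entry below $1/T$ to $1/T$. By Lemma~\ref{lem:valid}, such an entry lies outside $A$. It must come from a weight $t_s<1$, so there are at most $2T$ such entries. We add mass at most $2$, and the cost does not increase. Therefore
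\[
|y|\le k-\drop(x)+(1-\sigma)q+2\le k-\tfrac34\sigma q+2\le k-\sigma q/2,
\]
and $\sum_iy_i(1-y_i)\le\drop(x)+(1-\sigma)q+2\le3q$.

There are $O(T/\delta^2)$ oracle calls in total. Each returns a list of total size $O(n)$, so Lemma~\ref{lem:peel} gives the bounds on queries and time. \qed

\section{Rounding}\label{sec:rounding}

This section proves Theorem~\ref{thm:rounding}. Call a vertex $i$ \emph{open} if $y_i=1$ and \emph{fractional} if $0<y_i<1$. Let $\phi=\sum_iy_i(1-y_i)$. We use the parameters
\[
B=\frac{72}{\eta^2},\qquad p=\frac{\eta^2}{216\ln(3n/\eta)},\qquad R=\Big\lceil\frac{\ln(3n/\eta)}{p}\Big\rceil .
\]

\begin{algbox}
\textbf{Algorithm 3:} \textsc{Round}$(y)$

Repeat $R$ times:
\begin{enumerate}
\item For each fractional $i$, find its nearest unit of mass. That is, set $u_{ii}=y_i$, and then fill $u_{ih}\le y_h$ in order of $d(i,h)$ until $\sum_hu_{ih}=1$.
\item Let $\mu_h=\sum_{i\ne h}y_iu_{ih}$, where $i$ ranges over the fractional vertices. Set $g_h=1$ if $h$ is open, and $g_h=\min\{1,\,p(y_h+\mu_h/B)\}$ if $h$ is fractional.
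\item Each $h$ with $y_h>0$ \emph{fires} independently with probability $g_h$. If it fires, it \emph{strikes} each fractional $i\ne h$ independently with probability $pu_{ih}/g_h$.
\item Set $y_h=1$ for each $h$ that fired. Set $y_i=0$ for each $i$ that was struck and did not fire.
\end{enumerate}
Return the set of vertices with $y_i>0$.
\end{algbox}

The term $\mu_h/B$ makes a vertex that threatens much mass fire more often and strike less each time. This is what bounds the variance.

The process is well defined. We have $g_h\ge py_h\ge pu_{ih}$, and $|y|\ge1$ persists because mass is deleted only when some vertex is open. Line 1 needs one subset query of order $T+1$ from the support of $y$, which gives the stated running time. We will use three observations:
\begin{itemize}
\item $h$ strikes $i$ with probability exactly $pu_{ih}$;
\item the firings and strikes of different vertices $h$ are independent;
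\item $\sum_h\mu_h=\phi$.
\end{itemize}

\subsection{Number of Centers}

\begin{lemma}\label{lem:size}
With probability at least $1-\eta$, Algorithm 3 returns at most $|y|+\eta q$ vertices, where $y$ is its input.
\end{lemma}
\begin{proof}
Consider one round, and condition on the state before it. Let $F_h$ indicate that $h$ fires, let $H_{ih}$ indicate that $h$ strikes $i$, and put $N_i=\sum_hH_{ih}$. The indicator that $i$ is deleted is at least $N_i-\binom{N_i}{2}-N_iF_i$. So $|y|$ increases by at most $X+Y$, where
\[
X=\sum_h\Big((1-y_h)F_h-\sum_iy_iH_{ih}\Big),\qquad Y=\sum_{i\text{ fractional}}y_i\Big(\tbinom{N_i}{2}+N_iF_i\Big)\ge0 .
\]
We have $\E X\le(p\phi+p\phi/B)-p\phi=p\phi/B$. Also, $N_i$ is independent of $F_i$ and has mean $p(1-y_i)$, so $\E Y\le\frac12p^2\phi+p^2\phi+p^2\phi/B\le3p^2\phi$.

The terms of $X$ for different $h$ are independent. The variance of $(1-y_h)F_h$ is at most $py_h(1-y_h)+p\mu_h/B$. Conditioning on $F_h$ gives
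\[
\Var\Big(\sum_iy_iH_{ih}\Big)\le p\mu_h+\Big(\frac{p\mu_h}{g_h}\Big)^2g_h(1-g_h)\le(1+B)\,p\mu_h,
\]
because either $g_h=1$ or $p\mu_h/g_h\le B$. Hence $\Var X\le2p\phi\,(2+1/B+B)\le8Bp\phi$.

A fractional vertex keeps its mass until it fires or is struck. It survives a round with probability at most $e^{-py_i}e^{-p(1-y_i)}=e^{-p}$. If $\phi_t$ is the value of $\phi$ after $t$ rounds, then $\sum_tp\,\E\phi_t\le2\phi_0\le6q$. Moreover, no fractional vertex remains at the end, except with probability $ne^{-pR}\le\eta/3$.

Summing over rounds, the increase of $|y|$ is at most the sum of two terms. The first is a mean-zero martingale with variance at most $48Bq$. The second is a nonnegative variable with mean at most $6q(1/B+3p)\le\eta^2q/6$. By the inequalities of Chebyshev and Markov, and since $q\ge10^5/\eta^5$, each term exceeds $\eta q/2$ with probability at most $\eta/3$.
\end{proof}

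\subsection{Approximation Ratio}

Fix a client $j$ and write $d_i=d(j,i)$. Let $x$ be an optimal assignment of $j$ to the input vector $y$. At any time, let $J$ be the set of vertices with $x_i>0$ that are still fractional. Let $b$ be the distance from $j$ to the nearest open vertex, or the diameter of $G$ if none is open. Define
\[
s=\sum_{i\in J}x_i,\qquad D=\sum_{i\in J}x_id_i,\qquad\Psi=2D+(1-s)b .
\]
Primes denote values after one round.

\begin{lemma}\label{lem:drift}
In each round, $\E[\min\{b',\Psi'\}]\le(1+2p^2)\min\{b,\Psi\}$.
\end{lemma}
\begin{proof}
Since $b'\le b$, it suffices to prove the bound $(1+2p^2)\Psi$. For this proof put $x_h=0$ for $h\notin J$.

For $i\in J$, use an extra random variable to choose events $G_i\subseteq E_{ii}\subseteq\{i\text{ fires}\}$ of probabilities $px_i$ and $py_i$. Given that $i$ fires, these are independent of its strikes. For $h\notin J$ let $G_h=\emptyset$. For $h\ne i$, let $E_{ih}$ be the event that $h$ strikes $i$. Thus $\Pr[E_{ih}]=pu_{ih}$ for all $h$. The event $G=\bigcup_iG_i$ has probability at least $ps-p^2/2$.

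On $G$ we use $b'\le\sum_i\one[G_i]\,d_i$. Outside $G$ we use
\[
\Psi'\le\Psi+\sum_{i\in J}x_iQ_i,\qquad\text{where }Q_i=(b'-2d_i)\,\one[i\notin J'] .
\]
Together these give
\begin{equation}\label{eq:split}
\E[\min\{b',\Psi'\}]\le pD+(1-ps+p^2/2)\Psi+\sum_{i\in J}x_i\,\E\big[\one[\neg G]\,Q_i\big].
\end{equation}

Fix $i\in J$. Let $\beta_h=\min\{b,d_h\}-2d_i\ge-2d_i$, and let $N$ count the events $E_{ih}$ that occur. If $E_{ih}$ occurs, then $i\notin J'$ and $Q_i\le\beta_h$. If $N=0$, then $i$ can leave $J$ only by firing, so $Q_i\le0$. In all cases,
\[
Q_i\le\sum_h\one[E_{ih}]\,\beta_h+2d_i\tbinom N2 .
\]
Write $\Pr[E_{ih}\setminus G_h]=p\tilde u_h$. Independently of this event, the events $G_{h'}$ with $h'\neq h$ all fail with probability between $1-p$ and $1$. Since $\E\binom N2\le p^2/2$, we obtain
\begin{equation}\label{eq:Q}
\E\big[\one[\neg G]\,Q_i\big]\le p\sum_h\tilde u_h\beta_h+3p^2d_i .
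\end{equation}

Let $\bar u_h=\min\{u_{ih},x_h\}$. From $g_h\ge py_h$ we get $u_{ih}(1-x_h/y_h)\le\tilde u_h\le u_{ih}$ whenever $u_{ih}>0$. Hence $u_{ih}-\bar u_h\le\tilde u_h\le u_{ih}$. As $\beta_h\le d_h$, it follows that
\[
\sum_h\tilde u_h\beta_h\le\sum_h(u_{ih}-\bar u_h)\beta_h+\sum_{h\in J}\bar u_hd_h .
\]
The nonnegative coefficients $u_{ih}-\bar u_h$ sum to $(1-s)+\sum_{h'\in J}(x_{h'}-\bar u_{h'})$. Split them into one portion of mass $1-s$ and, for each $h'\in J$, one portion of mass $x_{h'}-\bar u_{h'}$.

On the first portion we use $\beta_h\le b-2d_i$. If the portion for $h'$ has positive mass, then $u_{ih'}<y_{h'}$. So every $h$ with $u_{ih}>0$ satisfies $d(i,h)\le d(i,h')\le d_i+d_{h'}$, which implies $\beta_h\le d_{h'}$. Altogether,
\[
\sum_h\tilde u_h\beta_h\le(1-s)(b-2d_i)+D .
\]
Substituting this into \eqref{eq:Q} and \eqref{eq:split} yields
\begin{align*}
\E[\min\{b',\Psi'\}]&\le\Psi+p\big(D-s\Psi+s(1-s)b-2(1-s)D+sD\big)+p^2(\Psi/2+3D)\\
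&=\Psi-p(1-s)D+p^2(\Psi/2+3D)\ \le\ (1+2p^2)\Psi .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Initially $\Psi\le2\sum_ix_id_i$, because every open vertex has $d_i\ge b$. At the end, the distance from $j$ to the output is at most $\min\{b,\min_{i\in J}d_i\}\le\min\{b,\Psi\}$. Our choice of $p$ and $R$ gives $(1+2p^2)^R\le1+\eta/2$. Summing Lemma~\ref{lem:drift} over all clients bounds the expected cost, and Lemma~\ref{lem:size} bounds the size.
\end{proof}

\section{Opening at Most $k$ Centers}\label{sec:exact}

It remains to find a set $A$ to which Theorem~\ref{thm:fractional} applies, and to handle the case in which $q$ is too small for concentration.

\subsection{Recentering}

Let $A_0$ be the solution from Fact~\ref{fact:thorup}. In this subsection, $V_a$ and $c_a$ refer to the cells of $A_0$. Let $d_a$ be the metric of the connected subgraph $G[V_a]$; note that $d_a(j,a)=d(j,a)$ for $j\in V_a$. Use Fact~\ref{fact:median} to find a $(1+\eps)$-approximate $1$-median $\hat a$ of each $G[V_a]$, and put $A=\{\hat a:a\in A_0\}$. The cells are disjoint, so this takes $\Ot(m/\eps^2)$ time. We have $|A|=k$ and $\cost(A)=O(\opt)$.

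If $k=1$, then $A$ is already a $(1+\eps)$-approximation. Assume from now on that $k\ge2$.

\begin{lemma}\label{lem:structure}
There is a set $O^*$ with $|O^*|\le k$ and $\cost(O^*)\le(1+O(\eps))\opt$ such that, for $q^*=|A\setminus O^*|$, either $q^*\le8/\eps^2$ or $|O^*\setminus A|\le(1-2\sigma)q^*$.
\end{lemma}
\begin{proof}
Let $O$ be an optimal solution with exactly $k$ centers. For $o\in O$, let $C_o$ be its cell, and put $n_o=|C_o|$ and $R_o=d(o,O\setminus\{o\})$. The balls $\mathcal B_o=\{v:d(v,o)<R_o/2\}$ are disjoint. Define
\[
\kappa_o=\sum_{j\in C_o}\big(d(j,o)+d(j,A_0)\big)+\sum_{a\in A_0\cap\mathcal B_o}c_a .
\]
Then $\sum_o\kappa_o=O(\opt)$. Call $o$ \emph{loose} if $n_oR_o\le\kappa_o/\eps$, and let $K$ be the number of loose centers.

If $o$ is not loose, then $d(o,A_0)\le\kappa_o/n_o<\eps R_o$, so $\mathcal B_o$ contains a center of $A_0$. Call such an $o$ \emph{clean} if $\mathcal B_o$ contains exactly one. Since $|A_0|=k$, at most $K$ of these $k-K$ balls contain two or more. So at least $k-2K$ centers are clean.

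\emph{Replacing the clean centers.} Let $o$ be clean, and let $a$ be the center of $A_0$ in $\mathcal B_o$. Abbreviate $\kappa=\kappa_o$ and $r=\kappa/n_o<\eps R_o$, so that $d(a,o)\le r$. The set $N=\{v:d(v,o)\le R_o/5\}$ is contained in both $C_o$ and $V_a$. Shortest paths from $N$ to $o$ stay in $N$, so $d_a(v,o)=d(v,o)$ for $v\in N$.

Vertices outside $N$ are at distance at least $R_o/5$ from $o$ and at least $R_o/10$ from $a$. Hence $|C_o\setminus N|\le5\eps n_o$ and $|V_a\setminus N|\le10\eps n_o$. In particular, $n_o/2\le|V_a|\le2n_o$.

Let $F(v)=\sum_{j\in V_a}d_a(j,v)$. Then $F(a)\le\kappa$ and $F(o)\le\kappa+2n_or=3\kappa$. By the choice of $\hat a$, we have $F(\hat a)\le2\kappa$ and $F(\hat a)\le F(o)+\eps\kappa$. Thus
\[
d_a(\hat a,o)\le\frac{F(\hat a)+F(o)}{|V_a|}\le10r .
\]
Removing the terms of $V_a\setminus N$ from the inequality $F(\hat a)\le F(o)+\eps\kappa$ gives
\[
\sum_{j\in N}d(j,\hat a)\le\sum_{j\in N}d(j,o)+\eps\kappa+10\eps n_o\cdot10r .
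\]
Each client of $C_o\setminus N$ pays at most $10r$ more at $\hat a$ than at $o$. So replacing $o$ by $\hat a$ increases the cost of $C_o$ by $O(\eps\kappa_o)$. It moves $o$ by at most $10\eps R_o\le R_o$.

\emph{Deleting loose centers.} Fix a nearest other center for each $o\in O$, and color $O$ red and blue at random. With probability $1/4$, a given center is red and its nearest neighbor is blue. So there is a set of at least $K/4$ loose centers that contains none of their nearest neighbors. Delete the $t=\lfloor\eps^2K/4\rfloor$ members of this set with the smallest $n_oR_o$. The clients of a deleted $o$ go to its nearest neighbor, or to the replacement of that neighbor, and each pays at most $2R_o$ more. The total increase is at most $2\eps^2\sum_o\kappa_o/\eps=O(\eps\opt)$.

Let $O^*$ be the result of both operations. It contains at least $k-2K$ centers of $A$, so $q^*\le2K$. It has at most $k-t$ centers, so $|O^*\setminus A|\le q^*-t$. If $K<4/\eps^2$, then $q^*\le8/\eps^2$. Otherwise $t\ge\eps^2K/8\ge2\sigma q^*$.
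\end{proof}

\subsection{Few Changes}

\begin{lemma}\label{lem:few}
We are given a set $A$ of $k$ centers with $U=\cost(A)$, and an integer $c\ge1$. Suppose that some $O^*$ satisfies $|O^*|\le k$, $|A\setminus O^*|\le c$, and $\cost(O^*)\le2U$. In time $(c/\eps)^{O(c)}\cdot\Ot(m)$ we can find, w.h.p., $k$ centers of cost at most $(2+\eps)\cost(O^*)+3\eps U$.
\end{lemma}
\begin{proof}
One trial picks $c_1,c_2\in\{0,\dots,c\}$ uniformly at random and then performs the following steps. It aborts if a step is impossible.
\begin{enumerate}
\item Draw $c_1$ vertices independently, each with probability proportional to its distance from $A$. Let $S$ be their union with $A$.
\item Repeat $c_2$ times: compute the cells of $S$, and delete a uniformly random center among those with $c_a>\eps U/c$.
\item Compute the cells of $S$, and color $S$ red and blue at random. Delete the $|S|-k$ red centers with the smallest values of $n_a\,d(a,\mathrm{blue})$.
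\end{enumerate}
A trial takes $O(cm\log n)$ time. We show that it succeeds with probability $(\eps/c)^{O(c)}$, so it is enough to repeat it and return the best result.

\emph{Step 1.} There are at most $c$ centers $o\in O^*\setminus A$. Let the cell of such an $o$ have $n_o$ clients and cost $c_o$. Call one of its clients $j$ \emph{good} if $d(j,o)\le(1+\eps)c_o/n_o$. At least $\eps n_o/2$ clients are good, and a good client serves the whole cell at cost at most $(2+\eps)c_o$.

If some good client is within $\eps U/(cn_o)$ of $A$, then a center of $A$ serves the cell at cost at most $(2+\eps)c_o+\eps U/c$. Otherwise, one draw is a good client with probability at least $\eps^2/(2c)$. So with probability $(\eps/c)^{O(c)}$, the set $S$ contains a set $O^+$ with
\[
\cost(O^+)\le(2+\eps)\cost(O^*)+\eps U\le7U
\]
and $|O^+|\le k$. Pad $O^+$ within $S$ to size exactly $k$, and let $L=S\setminus O^+$. Then $|L|\le c$.

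\emph{Step 2.} As long as $O^+\subseteq S$, we have $\cost(S)\le7U$, so at most $7c/\eps$ centers have $c_a>\eps U/c$. With probability $(\eps/c)^{O(c)}$, step 2 deletes only members of $L$ and stops when every remaining member has $c_a\le\eps U/c$. From now on, $L$ denotes these remaining members.

\emph{Step 3.} With probability at least $4^{-c}$, each $a\in L$ is red and its nearest center in $O^+$ is blue. By the choice of the deleted centers and \eqref{eq:move}, the output then has cost at most
\[
\cost(S)+\sum_{a\in L}n_a\,d(a,O^+)\le\cost(O^+)+2\sum_{a\in L}c_a\le\cost(O^+)+2\eps U .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Compute the recentered set $A$, and let $U=\cost(A)$, so that $\opt\le U=O(\opt)$. Put $\eta=\sigma/2$ and $q_0=\lceil10^5/\eta^5\rceil$. We generate solutions in two ways:
\begin{enumerate}
\item Run Lemma~\ref{lem:few} with $c=2q_0$.
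\item For each $q\in[q_0,k]$ of the form $\lceil(1+\sigma)^t\rceil$ with $t$ an integer, compute $y$ by Theorem~\ref{thm:fractional}. Round it $O(\eps^{-1}\log n)$ times by Theorem~\ref{thm:rounding}.
\end{enumerate}
We return the cheapest solution found that has at most $k$ centers. The time bounds of these routines hold whether or not their hypotheses do. By Fact~\ref{fact:query}, the total time is $2^{\poly(1/\eps)}\cdot\Ot(m)$.

Let $O^*$ and $q^*$ be as in Lemma~\ref{lem:structure}, and note that $\cost(O^*)\le2U$. If $q^*\le2q_0$, then the first method finds a solution of cost $(2+O(\eps))\opt$ w.h.p.

Otherwise $|O^*\setminus A|\le(1-2\sigma)q^*$, and one of the values $q$ that we try satisfies $q\le q^*\le(1+\sigma)q$. Form $O$ by adding $q^*-q$ centers of $A\setminus O^*$ to $O^*$. Then $|A\setminus O|=q$ and $|O\setminus A|\le(1-\sigma)q$. So Theorem~\ref{thm:fractional} gives a vector $y$ with $\cost(y)\le(1+O(\eps))\opt$ and $|y|\le k-\eta q$.

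One rounding of $y$ has at most $k$ centers, except with probability $\eta$. By Markov's inequality, its cost is at most $(1+\eps)(2+\eta)\cost(y)$ with probability at least $\eps/2$. Both events hold with probability at least $\eps/4$, so some repetition succeeds w.h.p. Rescaling $\eps$ by a constant completes the proof. \qed

\end{document}
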